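\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\bV}{\mathbb V}\newcommand{\bU}{\mathbb U}
\newcommand{\fp}{\mathfrak p}\newcommand{\fu}{\mathfrak u}\newcommand{\fg}{\mathfrak g}
\newcommand{\cF}{\mathcal F}\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\U}{U}\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Pol}{Pol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hodge classes and the Jacquet--Langlands correspondence for unitary Shimura varieties}
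\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the theta correspondence between compact unitary Shimura varieties of the same signature is induced by Hodge classes, in every rank. The Jacquet--Langlands transfer between inner forms is therefore an isomorphism of rational Hodge structures as soon as one suitable twist of the standard $L$-function is non-zero at the center. Two twists make it Galois equivariant. We establish the required non-vanishing in rank at most three, and in rank four in the Steinberg case, by means of Fourier--Jacobi and Bessel periods.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the 1970s, Langlands proposed a description of the cohomology of a Shimura variety which involves only automorphic parameters and the Hodge cocharacter. Two inner forms with the same real points should thus give the same Galois representations. The Tate conjecture then predicts an algebraic cycle, on the product of the two varieties, which realizes the Jacquet--Langlands transfer. Such a cycle would identify the two rational Hodge structures. This consequence is invisible to the trace formula.

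For Shimura curves in weight two, the cycle exists by Faltings' theorem \cite{Fal}. Period relations for Hilbert modular surfaces were studied in \cite{Oda,MR}. Ichino and Prasanna \cite{IP} constructed a Hodge class for compact quaternionic Shimura varieties of any dimension, and proved its Galois invariance assuming Kottwitz's conjecture. Their construction rests on the exceptional isogeny from $\SU(2,2)$ to $\mathrm{SO}(4,2)$, which confines it to $\GL_2$. In higher rank there are geometric transfers in characteristic $p$ \cite{Hel,vHS} and relations between Petersson norms \cite{Har,GHL}. We know of no comparison of the Hodge structures themselves.

The Gan--Gross--Prasad conjecture for Fourier--Jacobi periods, proved by Boisseau, Lu and Xue \cite{BLX}, relates central $L$-values to integrals against a theta function. The goal of this paper is to show that the same theta function, viewed as a cohomology class, realizes the transfer between inner forms of unitary groups of any rank. Our results are as follows.

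\subsection{Hodge structures attached to automorphic representations}

\subsubsection{Shimura varieties}
Let $E/F$ be a CM extension with quadratic character $\eta_{E/F}$, and let $\A$ be the adeles of $F$. Fix $n\geq2$ and, for each real place $v$, a signature $(p_v,q_v)$ with $p_v+q_v=n$. We assume that $p_vq_v=0$ for at least one $v$. A Hermitian space $V$ is \emph{admissible} if it has these signatures.

Fix isomorphisms $E_v\simeq\C$. Let $h_v(z)$ act by $1$ on a maximal positive subspace $V_{v,+}$ and by $z/\bar z$ on its orthogonal $V_{v,-}$. This defines a tower $X_V$ of smooth projective Shimura varieties for $\U(V)$, of dimension $d=\sum_vp_vq_v$. An irreducible algebraic representation $V_\lambda$ of $\prod_v\U(p_v,q_v)$ gives a variation of Hodge structure of weight zero on $X_V$, with coefficients in a number field.

\subsubsection{Members of a packet}
Let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_n(\A_E)$ of weight $\lambda$. This means that $\Pi_\infty$ is the base change of the discrete series having the infinitesimal character of $V_\lambda^\vee$. A \emph{member} is an irreducible representation $\pi$ of $\U(V)(\A_f)$, for some admissible $V$, whose base change is $\Pi_f$. For a large enough number field $L\subset\C$, set
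\[
N(\pi)=\Hom_{\U(V)(\A_f)}\bigl(\pi,H^d(X_V,V_\lambda)\bigr),
\]
computed with coefficients in $L$. This is a rational Hodge structure with an action of $L$, of rank $\prod_v\binom n{q_v}$ over $L$. The space $N(\pi)\otimes\Q_\ell$ carries a Galois action.

The problem is to compare $N(\pi)$ and $N(\pi')$ for two members. By Poincar\'e duality, an $L$-linear isomorphism of Hodge structures between them is induced by a Hodge class on $X_V\times X_{V'}$.

\subsection{The main theorems}

\subsubsection{Links}
Let $\psi$ be a non-trivial character of $F\backslash\A$, and let $\chi$ be a Hecke character of $E$ restricting to $\eta_{E/F}^n$. They define a theta correspondence $\theta_{\psi,\chi}$ between unitary groups in $n$ variables, which preserves $L$-parameters (\S\ref{ss:theta}). The character $\psi$ also determines a CM type $\Phi(\psi)$ (\S\ref{ss:fock}). In the coordinates given by $\Phi(\psi)$, each archimedean parameter of $\Pi\otimes\chi$ is a sum of characters $(z/\bar z)^b$ with $b\in\frac12+\mathbb Z$. We call these numbers $b$ the \emph{exponents}.

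\begin{definition}\label{d:link}
A \emph{link} from $\pi$ to $\pi'$ is a pair $(\psi,\chi)$ such that
\begin{enumerate}
\item $\pi'_v\simeq\theta_{\psi,\chi}(\pi_v)$ for every finite place $v$;
\item all the exponents of $\Pi\otimes\chi$ are negative;
\item $L(\frac12,\Pi\otimes\chi)\neq0$.
\end{enumerate}
Its \emph{type} is $\Phi(\psi)$. It is \emph{strict} if all the exponents are at most $-\frac32$.
\end{definition}

Condition (1) prescribes local root numbers, and (2) holds once $\chi$ has large enough infinity type.

\begin{theorem}\label{t:hodge}
Let $n$, the signatures and $\lambda$ be arbitrary. If there is a link from $\pi$ to $\pi'$, then $N(\pi)$ and $N(\pi')$ are isomorphic rational Hodge structures with coefficients in $L$.
\end{theorem}

\subsubsection{Galois equivariance}
The next result does not assume Kottwitz's conjecture.

\begin{theorem}\label{t:tate}
Assume that there are a member $\sigma$ and strict links from $\pi$ to $\sigma$ and from $\pi'$ to $\sigma$, of complex conjugate types. Then there is an $L$-linear isomorphism of Hodge structures $N(\pi)\simeq N(\pi')$ which, for every $\ell$, commutes with an open subgroup of the Galois group after tensoring with $\Q_\ell$.
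\end{theorem}

\subsubsection{Results without hypotheses on $L$-values}

\begin{theorem}\label{t:uncond}
The following assertions hold.
\begin{enumerate}
\item If $n\leq3$, the conclusion of Theorem~\ref{t:tate} holds for any two members.
\item Let $n=4$ and $V\not\simeq V'$. Assume that $\Pi_v$ is a twist of the Steinberg representation wherever $V_v\not\simeq V'_v$, and that $\pi_v\simeq\pi'_v$ at the other finite places. Then $N(\pi)\simeq N(\pi')$ as Hodge structures.
\item For any $n$, any $\lambda$ and any admissible $V,V'$, there are infinitely many $\Pi$ with members $\pi$ on $V$ and $\pi'$ on $V'$ such that $N(\pi)\simeq N(\pi')$ as Hodge structures.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not settle the problem in full. For $n\geq5$, we do not prove that a given pair of members is linked. In the Steinberg case condition (1) can always be met (Lemma~\ref{l:local}), and what is missing is a non-vanishing statement of the kind assumed in \cite{Har}. For some other local parameters no character satisfies (1). We also do not prove that our Hodge classes are algebraic.
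\end{remark}

\subsection{Strategy of the proof}

\subsubsection{A non-holomorphic embedding}
The group $\U(V)\times\U(V')$ acts on the Hermitian space $\Hom_E(V,V')$, whose negative index at $v$ is $2p_vq_v$. The Weil representation of the large unitary group has cohomology in exactly that degree. It therefore gives a class of degree $2d$ on $X_V\times X_{V'}$. The Rallis inner product formula and a computation in the Fock model show that this class induces an isomorphism over $\C$.

The map from $X_V\times X_{V'}$ to the large locally symmetric space is not holomorphic. Nevertheless, once enough positive lines are added, \emph{every} class of degree $2d$ on the large space pulls back to a Hodge class. As rational classes span the cohomology, one of them induces an isomorphism. The idea of finding purity on a larger space, and then choosing a rational class by density, is taken from \cite{IP}.

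\subsubsection{Galois action and non-vanishing}
For Theorem~\ref{t:tate}, we show that the composite of two Weil classes extends to the Shimura variety $X_{V\oplus V'}$, where it lies in a piece of rank one. For Theorem~\ref{t:uncond}, we produce links from non-zero periods of auxiliary cusp forms, using \cite{BLX,BPC}. This way of proving non-vanishing follows Prasad \cite{Pra} and Jiang--Zhang \cite{JZ}.

\subsection{Organization of the paper}
Section~\ref{s:prelim} collects what we need on cohomology and packets. Part~1 constructs the Hodge classes: Theorem~\ref{t:hodge} is proved in Section~\ref{s:action} and Theorem~\ref{t:tate} in Section~\ref{s:galois}. Part~2 constructs links and proves Theorem~\ref{t:uncond}.

\section{Preliminaries on cohomology and packets}\label{s:prelim}

\subsection{Cohomology of compact quotients}

\subsubsection{Differential forms}
Let $\bV$ be a Hermitian space which is definite at some real place. Put $G=\U(\bV)$, so that $[G]=G(F)\backslash G(\A)$ is compact. At each real place choose a decomposition $\bV_v=\bV_+\oplus\bV_-$ into positive and negative parts. Let $K$ be their common stabilizer and $\fg=\mathfrak k\oplus\fp$ the complexified Cartan decomposition. After choosing $E_v\simeq\C$, we have $\fp_v=\Hom(\bV_+,\bV_-)\oplus\Hom(\bV_-,\bV_+)$.

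Let $X_\bV$ be the tower of manifolds $[G]/KK_f$. Its cohomology is the limit over the levels $K_f$. For an algebraic representation $M$, it is computed by the complex $(\Lambda^\bullet\fp^\vee\otimes M\otimes C^\infty([G]))^K$. Matsushima's formula \cite{BW} reads
\begin{equation}\label{e:mats}
H^i(X_\bV,M)=\bigoplus_\varpi m(\varpi)\,H^i(\fg,K;\varpi_\infty\otimes M)\otimes\varpi_f.
\end{equation}

\subsubsection{Hodge types}\label{ss:types}
Let $X$ be one of our Shimura varieties, or a product of two. Let $M$ be defined over $L$. The Hodge structure $H^i(X,M)$ has complexification $\bigoplus_{\iota:L\to\C}H^i(X,M^\iota)$. A \emph{Hodge class} in degree $2d$ is an $L$-rational class which has type $(d,d)$ for every $\iota$.

By \cite{Zuc}, the Hodge decomposition is induced by the action of $h$ on $\Lambda^i\fp^\vee\otimes M^\iota$. In particular, a closed form of degree $2d$ with values in the $h$-fixed part of this space represents a class of type $(d,d)$.

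\subsubsection{Cohomological representations}\label{ss:vz}
We use the following results of Vogan and Zuckerman \cite[\S5]{VZ}. Let $M$ be an irreducible algebraic representation of $\U(P,Q)$, and let $\Lambda$ be the highest weight of $M^\vee$. The irreducible unitary representations having cohomology with coefficients in $M$ are the modules $A_{\mathfrak q}(\Lambda)$. Here $\mathfrak q=\mathfrak l\oplus\fu$ has a Levi subgroup $\prod_i\U(P_i,Q_i)$ of which $\Lambda$ is a character.

Such a module is determined by $\Lambda$ and $\fu\cap\fp$. Its cohomology vanishes below the degree
\[
R=PQ-\sum_iP_iQ_i,
\]
and is one-dimensional in degree $R$. All its cochains are closed. They involve only the $K$-type of highest weight $\Lambda+2\rho(\fu\cap\fp)$, which has multiplicity one. A discrete series has cohomology only in degree $PQ$.

\subsection{Packets}\label{ss:packets}
We use the endoscopic classification for generic parameters \cite{KMSW,CZ}. Its remaining inputs are supplied by \cite{AGIKMS,HD}. The representation $\Pi$ is tempered \cite{Car}. Let $\phi_v$ be its parameter at $v$.

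\subsubsection{Labels}
For a non-split place $v$, let $I_v$ be the set of distinct irreducible summands of $\phi_v$ which are conjugate self-dual of sign $(-1)^{n-1}$. For split $v$, let $I_v$ be empty. A \emph{label} at $v$ is a function $s_v:I_v\to\{\pm1\}$.

Fix a global Whittaker datum. The labels at $v$ parametrize the pairs $(V_v,\pi_v)$ with parameter $\phi_v$, and the trivial label gives a generic representation. The product $s_v(z)$ of the values of $s_v$, counted with multiplicities, gives the discriminant of $V_v$ relative to that of a fixed quasi-split space.

Let $\cS$ be the group of families $s=(s_v)$, trivial almost everywhere, with $\prod_vs_v(z)=1$. Each $s\in\cS$ defines a global space $V^s$ and a representation $\pi^s$ of $\U(V^s)(\A)$. As $\Pi$ is cuspidal, $\pi^s$ is cuspidal of multiplicity one, and these are all the discrete representations with parameter $\Pi$. For a member $\pi$ we therefore have
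\begin{equation}\label{e:N}
N(\pi)_\C:=N(\pi)\otimes_L\C=\bigoplus_\tau H^d(\fg,K;\tau\otimes V_\lambda),
\end{equation}
where $\tau$ runs over the discrete series with the infinitesimal character of $V_\lambda^\vee$. Each summand is a line.

\subsubsection{Root numbers}
Fix a non-trivial character $\psi^E$ of $\A_E/(E+\A)$. For $a\in\A^\times$ and $\chi$ as above, define labels by
\[
\kappa_a(\phi)=\eta_{E/F,v}(a_v)^{\dim\phi},\qquad
\epsilon_\chi(\phi)=\epsilon(\tfrac12,\phi\otimes\chi_v,\psi_v^E),\qquad\phi\in I_v.
\]
At a real place, $\epsilon_\chi(\phi)$ is the sign of the exponent of $\phi\otimes\chi_v$, up to a sign independent of $\phi$ and $\chi$.

\subsection{Twists}\label{ss:twist}
Let $\alpha$ be a character of $[\U(1)]$. Put $\alpha_E(x)=\alpha(x/\bar x)$, and write $\alpha$ also for $\alpha\circ\det$. The latter spans a line $N(\alpha)\subset H^0(X_V,\alpha_\infty^{-1})$. This line is pulled back from a Shimura variety for $\U(1)$ which does not depend on the admissible space $V$.

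Cup product gives $N(\pi\otimes\alpha)\simeq N(\pi)\otimes N(\alpha)$, compatibly with Hodge structures and Galois actions. In our theorems we may therefore twist all members by the same character. We may also enlarge $L$, because invertibility is a Zariski open condition on a space of morphisms.

\part{Construction of Hodge classes}

\section{Weil classes}

\subsection{The Fock model}\label{ss:fock}
Fix a non-zero element of trace zero in $E$, which we use to turn Hermitian spaces into skew-Hermitian ones. Let $\mu$ be a Hecke character of $E$ extending $\eta_{E/F}$. We denote by $\omega_\bV$ the Weil representation of $\U(\bV)(\A)$ attached to $(\psi,\mu)$ \cite{Kud}. Theta series give an equivariant map $\omega_\bV\to C^\infty([\U(\bV)])$.

There is a unique CM type $\Phi(\psi)$ with the following property. Use it to identify each $E_v$ with $\C$, and take $\mu_v(z)=(z/\bar z)^{1/2}$. Then the Fock model at $v$ is
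\[
\cF=\Pol(\bV_+)\otimes\Sym(\bV_-)\otimes\det\bV_-,
\]
with the natural action of $K$. We write $x$ for the variable in $\bV_+$. An element $X\in\Hom(\bV_+,\bV_-)$ acts as multiplication by a fixed multiple of $Xx\in\Sym^1\bV_-$. The elements of $\Hom(\bV_-,\bV_+)$ annihilate $\Pol(\bV_+)\otimes\det\bV_-$.

Replacing $\psi$ by $\psi_a=\psi(a\,\cdot)$ changes $\Phi(\psi)$ exactly at the places where $a<0$. From now on $\mu$ is chosen as above, and weights are written in these coordinates.

\subsection{The cocycle}
Let $Q=\dim\bV_-$ and $k\geq0$. Define a $K$-equivariant map $\varphi_k:\Lambda^Q\fp\to\cF\otimes\Sym^k\bV$ by
\begin{equation}\label{e:cocycle}
\varphi_k(X_1,\dots,X_Q)(x)=(X_1x\wedge\dots\wedge X_Qx)\otimes x^k\in\det\bV_-\otimes\Sym^k\bV.
\end{equation}
Its coefficients lie in $\Pol(\bV_+)\otimes\det\bV_-$. It vanishes when an argument lies in $\Hom(\bV_-,\bV_+)$. For $k=0$ this is Anderson's cocycle \cite{And}, see also \cite{BMM}. The coefficients are added as in \cite{FM}.

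\begin{lemma}
The cochain $\varphi_k$ is closed.
\end{lemma}

\begin{proof}
We have $d\varphi_k(X_0,\dots,X_Q)=\sum_i(-1)^iX_i\,\varphi_k(\dots,\widehat X_i,\dots)$. An element of $\Hom(\bV_-,\bV_+)$ kills both the coefficients of $\varphi_k$ and $x^k$. We may thus assume that all $X_i$ lie in $\Hom(\bV_+,\bV_-)$. The actions on $\cF$ and on $\Sym^k\bV$ then each contribute a linear image of
\[
\sum_i(-1)^iX_ix\otimes\bigwedge_{j\neq i}X_jx.
\]
This is an alternating function of $Q+1$ vectors in a space of dimension $Q$, so it is zero.
\end{proof}

Let $k=(k_v)$, and let $f$ be a vector in the finite part of $\omega_\bV$. The theta series of $\bigotimes_v\varphi_{k_v}\otimes f$ defines the \emph{Weil class}
\[
\Theta_{\bV,k}(f)\in H^{\sum_vQ_v}(X_\bV,\Sym^k\bV).
\]

\begin{lemma}\label{l:sum}
Let $\bV=\bV_1\oplus\bV_2$ and $k=k_1+k_2$. Restrict $\Theta_{\bV,k}(f_1\otimes f_2)$ to $X_{\bV_1}\times X_{\bV_2}$. Its component in $\Sym^{k_1}\bV_1\otimes\Sym^{k_2}\bV_2$ is a non-zero multiple of $\Theta_{\bV_1,k_1}(f_1)\cup\Theta_{\bV_2,k_2}(f_2)$.
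\end{lemma}

\begin{proof}
The Weil representation and its theta series are multiplicative. Put $x=x_1+x_2$ in \eqref{e:cocycle}, take each $X_i$ in one of the two factors, and expand $x^k$.
\end{proof}

\subsection{The theta correspondence}\label{ss:theta}
Let $V$ and $W$ be Hermitian spaces. Give $\bV=\Hom_E(V,W)$ the form $\operatorname{tr}(y^*x)$. Then $\U(V)\times\U(W)$ acts on $\bV$, and $\omega_\bV$ restricts to a Weil representation of this dual pair.

Assume that $\dim V=\dim W=n$. The splitting character on each factor is then $\mu^n$. Write $\chi=\mu^{-n}\alpha_E$ and set $\omega_{\psi,\chi}=\omega_\bV\otimes(\alpha\boxtimes\alpha^{-1})$. We write $\pi'_v=\theta_{\psi,\chi}(\pi_v)$ if $\pi_v^\vee\boxtimes\pi'_v$ is a quotient of $\omega_{\psi,\chi,v}$. We use the following facts.

\begin{itemize}
\item[(T1)] Howe duality holds, with multiplicity one, for dual pairs of any size \cite{How,GT}. In equal rank, each $\pi_v$ lifts to exactly one space $W_v$ \cite{GI,Pau}.

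\item[(T2)] At finite places, $\theta_{\psi_a,\chi}$ preserves the parameter and multiplies the label by $\epsilon_\chi\kappa_a\kappa_{c'}$ \cite[Theorem~4.4]{GI}. Here $c'$ depends only on $\psi$ and on the normalizations.

\item[(T3)] At a real place, let $\tau$ be a discrete series of $\U(p,q)$ such that all exponents of its parameter twisted by $\chi$ are negative. Then $\tau$ lifts to $\U(p,q)$, and its lift is $\tau$ \cite{Li,Pau}.

\item[(T4)] Consider a cuspidal representation with parameter $\Pi$. If $L(\frac12,\Pi\otimes\chi)\neq0$, the spaces $W_v$ in (T1) come from a global space $W$, and the global theta lift to $\U(W)$ is non-zero. Conversely, a non-zero lift to an anisotropic space of dimension $n$ forces $L(\frac12,\Pi\otimes\chi)\neq0$ \cite[\S\S9--10]{Yam14}.
\end{itemize}

\section{Purity in the stable range}

Let $V,W$ be admissible and $\bV=\Hom_E(V,W)$. At a real place we have
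\[
\bV_+=\Hom(V_+,W_+)\oplus\Hom(V_-,W_-),\qquad
\bV_-=\Hom(V_+,W_-)\oplus\Hom(V_-,W_+).
\]
Thus $Q_v=2p_vq_v$ and $\sum_vQ_v=2d$. Let $\bV_0$ be totally positive definite of dimension $2d+1$, and put $\bV^\sharp=\bV\oplus\bV_0$. This space is definite at some real place. Letting $\U(V)\times\U(W)$ act trivially on $\bV_0$, we get a smooth map $j:X_V\times X_W\to X_{\bV^\sharp}$.

\begin{prop}\label{p:pure}
Let $M$ be an algebraic representation of $\U(\bV^\sharp)$ over $L$. Then $j^*$ sends every $L$-rational class in $H^{2d}(X_{\bV^\sharp},M)$ to a Hodge class.
\end{prop}

\begin{proof}
It suffices to show that, for an irreducible $M$ over $\C$, all pulled back classes have type $(d,d)$. By \eqref{e:mats}, we may take the class to be a tensor product of cochains of modules $A_{\mathfrak q}(\Lambda)$. Each factor has degree at most $2d$.

Fix a real place and let $(P,Q)$ be the signature of $\bV^\sharp$, so that $P>2d$. If two blocks of the Levi subgroup had $Q_i\geq1$, say for $i=1,2$, we would get
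\[
R=\sum_iQ_i(P-P_i)\geq2P-P_1-P_2\geq P>2d.
\]
This is impossible, so the Levi subgroup contains $\U(Q)$. Both $\Lambda$ and $2\rho(\fu\cap\fp)$ are characters of its intersection with $K$. Hence $\U(Q)$ acts by a power of the determinant on the $K$-type of \S\ref{ss:vz}. The form therefore takes values in the $\SU(Q)$-fixed part of $\Lambda^\bullet\fp^\vee\otimes M$.

Now consider the image of $(h_V(z),h_W(z))$. It acts trivially on $\bV_+\oplus\bV_0$. On the two summands of $\bV_-$ it acts by inverse scalars, and these summands have the same dimension $p_vq_v$. So it lies in $\SU(Q)$. The pulled back form thus takes values in the $h$-fixed part, and we conclude by \S\ref{ss:types}.
\end{proof}

\section{The theta correspondence on cohomology}\label{s:action}

In this section $\chi=\mu^{-n}$. The exponents of $\Pi\otimes\chi$ at $v$ are the numbers $-\lambda_{v,i}-n+i-\frac12$. They are all negative exactly when each $\lambda_v$ is a partition, which we assume. Put $k_v=|\lambda_v|$.

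The Cauchy formula gives a projection $\Sym^k\Hom(V,W)\to V_\lambda^\vee\otimes W_\lambda$. Suitably normalized, it sends $x^k$ to the map $V_\lambda\to W_\lambda$ induced by $x$. Let $\varphi_\lambda$ be the image of the restricted cocycle, and let
\[
\Theta_\lambda(f)\in H^{2d}(X_V\times X_W,V_\lambda^\vee\boxtimes W_\lambda)
\]
be the image of the Weil class.

\subsection{The archimedean computation}
Fix a real place, drop it from the notation, and identify $W$ with $V$. Let $\tau$ be a discrete series with the infinitesimal character of $V_\lambda^\vee$. By (T3) there is a non-zero equivariant map $r:\cF\to\tau^\vee\boxtimes\tau$.

\begin{lemma}\label{l:arch}
The component of $r(\varphi_\lambda)$ of bidegree $(pq,pq)$ is non-zero.
\end{lemma}

\begin{proof}
An element $(\xi,\zeta)\in\fp_V\oplus\fp_W$ acts on $\bV$ by $x\mapsto\zeta x-x\xi$. The identity map $x=1$ lies in $\bV_+$, and $\bV_-$ is identified with $\fp_V$. By \eqref{e:cocycle},
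\[
\varphi_\lambda\bigl((\xi_1,\zeta_1),\dots,(\xi_Q,\zeta_Q)\bigr)(1)=\bigwedge_{i=1}^Q(\zeta_i-\xi_i)\otimes\mathrm{id}_{V_\lambda},\qquad Q=2pq.
\]
Put $C=\Lambda^{pq}\fp_V^\vee\otimes V_\lambda$. The wedge product identifies $\Lambda^{pq}\fp_V^\vee\otimes V_\lambda^\vee$ with $C^\vee$. The formula shows that the $(pq,pq)$-component of $\varphi_\lambda(1)$ is a non-zero multiple of the identity of $C$.

Let $\nu$ be the lowest $K$-type of $\tau$. Its dual occurs once in $C$ by \S\ref{ss:vz}. The component of $\varphi_\lambda$ along $\nu\boxtimes\nu^\vee\subset C^\vee\otimes C$ is therefore non-zero. Its coefficients span a subspace $\mathcal H\simeq\nu^\vee\boxtimes\nu$ of $\Pol^{Q+k}(\bV_+)\otimes\det\bV_-$. It remains to show that $r(\mathcal H)\neq0$.

The space $\mathcal H$ is killed by all of $\Hom(\bV_-,\bV_+)$, so it consists of joint harmonics in the sense of \cite{How}. A scalar $t\in\U(V)$ acts on $\Pol^a\otimes\Sym^b\otimes\det\bV_-$ by $t^{a-b-Q}$. Since $\tau^\vee$ has a central character, its $K$-types can occur in $\cF$ only when $a-b=Q+k$. They then have degree $a+b\geq Q+k$. Hence $\nu^\vee$ is a $K$-type of minimal degree in $\tau^\vee$. By \cite[Lemmas~3.3 and~4.1]{How}, $r$ is injective on the joint harmonics of this type.
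\end{proof}

\subsection{The global computation}
A class $\xi\in H^{2d}(X_V\times X_W,V_\lambda^\vee\boxtimes W_\lambda)$ defines a map
\[
\xi_*:H^d(X_V,V_\lambda)\to H^d(X_W,W_\lambda)
\]
by cup product and integration along $X_V$. We normalize the integration by a Haar measure on $\U(V)(\A_f)$ with rational volumes. If $\xi$ is a Hodge class, then $\xi_*$ is a morphism of Hodge structures.

\begin{prop}\label{p:iso}
Let $(\psi,\mu^{-n})$ be a link from a member $\pi$ on $V$ to a member $\pi'$ on $W$. There are an isomorphism $t:N(\pi)_\C\to N(\pi')_\C$ and a surjective map $\beta:\omega_{\bV,f}\otimes\pi\to\pi'$ such that
\[
\Theta_\lambda(f)_*(y\otimes u)=t(y)\otimes\beta(f\otimes u),\qquad y\in N(\pi)_\C,\quad u\in\pi.
\]
\end{prop}

\begin{proof}
Let $\beta$ be the map given by condition (1) of Definition~\ref{d:link}. Let $\tau$ be as in \eqref{e:N}. By (T3) and (T4), the global theta lift of $\tau\otimes\pi$ is non-zero. By (T1), it is the automorphic representation $\tau\otimes\pi'$. Moreover the lifting map is the tensor product of $\beta$ and of the archimedean maps $r$, up to a non-zero constant.

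Let $y$ lie in the line of \eqref{e:N} indexed by $\tau$. The form $\Theta_\lambda(f)_*(y\otimes u)$ is obtained by lifting the coefficients of $y\otimes u$. It thus equals $t_\tau(y)\otimes\beta(f\otimes u)$. Here $t_\tau(y)$ is a non-zero multiple of the contraction of $y$ with $\bigotimes_vr(\varphi_{\lambda_v})$. The cochain lines of $\tau$ and $\tau^\vee$ are in perfect duality, so $t_\tau\neq0$ by Lemma~\ref{l:arch}. We take $t=\bigoplus_\tau t_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hodge}]
By \S\ref{ss:twist}, we may assume that $\chi=\mu^{-n}$. Write $W=V'$. Choose $f$, an $L$-rational vector $u\in\pi$ and an $L$-rational smooth linear form $u^*$ on $\pi'$ such that $u^*(\beta(f\otimes u))\neq0$.

Let $H$ be the $L$-vector space $H^{2d}(X_{\bV^\sharp},\Sym^k\bV^\sharp)$. For $\xi\in H$, apply $j^*$ and the projections
\[
\Sym^k\bV^\sharp\to\Sym^k\bV\to V_\lambda^\vee\otimes W_\lambda.
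\]
The result $\xi'$ is a Hodge class by Proposition~\ref{p:pure}. Define $t_\xi:N(\pi)\to N(\pi')$ as follows. Send $y$ to $\xi'_*(y\otimes u)$, project to the $\pi'$-isotypic part $N(\pi')\otimes\pi'$, and apply $u^*$. Then $t_\xi$ is an $L$-linear morphism of Hodge structures, and it depends linearly on $\xi$.

The class $\Theta_{\bV_0,0}(f_0)$ is a function on a finite set. For suitable $f_0$ it is non-zero at the base point. By Lemma~\ref{l:sum}, the element $\xi=\Theta_{\bV^\sharp,k}(f\otimes f_0)$ of $H\otimes_L\C$ has $\xi'$ equal to a non-zero multiple of $\Theta_\lambda(f)$. By Proposition~\ref{p:iso}, $t_\xi$ is invertible for this $\xi$.

Fix a level at which $\xi$ is defined. On that finite-dimensional part of $H$, the function $\det t_\xi$ is a non-zero polynomial. It is therefore non-zero at some $L$-rational point.
\end{proof}

\section{Galois equivariance}\label{s:galois}

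In this section we prove Theorem~\ref{t:tate}. Let $\pi,\pi',\sigma$ be members on $V,V',W$, and let $(\psi,\chi)$ and $(\psi',\chi')$ be the two links.

\subsection{Normalization}
After twisting, we may assume that $\chi=\mu^{-n}$. By complex conjugation, $(\psi'^{-1},\chi'^{-1})$ is a link from $\pi'^\vee$ to $\sigma^\vee$, of type $\Phi(\psi)$. Thus $\psi'^{-1}=\psi_a$ with $a$ totally positive. Rescaling the form on $V'$, which does not change $X_{V'}$, we may assume that $a=1$.

Write $\chi'^{-1}=\mu^{-n}\alpha_E$ and put $\pi''=\pi'^\vee\otimes\alpha$. Then $(\psi,\mu^{-n})$ is a link from $\pi$ to $\sigma$, and also from $\pi''$ to $\sigma^\vee\otimes\alpha$.

Let $\alpha_v=\det^{-m_v}$ at the real places. The weight $\lambda''$ of $\pi''$ is given by $\lambda''_{v,i}=m_v-\lambda_{v,n+1-i}$. Both $\lambda_v$ and $\lambda''_v$ are partitions. As the links are strict, we have $m_v\geq1$.

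\subsection{A class on a larger Shimura variety}
Put $\bU=V\oplus V'$. It is definite at some real place, and $X_V\times X_{V'}\to X_\bU$ is a morphism of Shimura varieties. Let $M$ be the dual of the representation of $\U(\bU)$ of highest weight $(m^n,0^n)$. By the Cauchy formula, the $\det^m$-isotypic quotient of $\Sym^{nm}\Hom(\bU,W)$ under $\U(W)$ is $M\otimes\det^m$.

The Weil class of $\Hom(\bU,W)$ has degree $4d$. Restrict it to $X_\bU\times X_W$ and project its coefficients to $M\otimes\det^m$. Then multiply by $\alpha^{-1}\in H^0(X_W,\det^{-m})$ and integrate along $X_W$. We obtain classes
\[
\Xi(f)\in H^{2d}(X_\bU,M).
\]

Apply the Cauchy formula to $\Hom(V,W)$ and $\Hom(V',W)$ separately. It shows that $V_\lambda^\vee\boxtimes V'^\vee_{\lambda''}$ is a summand of $M$. The projection onto it is given by the invariant pairing $W_\lambda\otimes W_{\lambda''}\to\det^m$. By Lemma~\ref{l:sum}, there is thus a constant $c\neq0$ such that
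\begin{equation}\label{e:compose}
\int_{X_V\times X_{V'}}\Xi(f_1\otimes f_2)\cup y_1\cup y_2
=c\int_{X_W}\Theta_\lambda(f_1)_*y_1\cup\Theta_{\lambda''}(f_2)_*y_2\cup\alpha^{-1}
\end{equation}
for $y_1\in H^d(X_V,V_\lambda)$ and $y_2\in H^d(X_{V'},V'_{\lambda''})$.

Use Proposition~\ref{p:iso} for both links, and Poincar\'e duality on $X_W$. We find $f_1,f_2$ and vectors $u\in\pi$, $u''\in\pi''$ for which \eqref{e:compose} is a perfect pairing between $N(\pi)_\C\otimes u$ and $N(\pi'')_\C\otimes u''$. In particular $\Xi\neq0$.

The coefficients of $\Xi(f)$ are theta lifts of the character $\alpha^{-1}$ of $\U(W)$. These lifts span a semisimple representation $\varpi$ of $\U(\bU)(\A)$. It is irreducible by (T1). Put
\[
N(\varpi)=\Hom_{\U(\bU)(\A_f)}\bigl(\varpi_f,H^{2d}(X_\bU,M)\bigr).
\]

\begin{lemma}\label{l:rank}
The space $N(\varpi)$ has rank one over $L$.
\end{lemma}

\begin{proof}
Fix a real place, where $\bU$ has signature $(2p,2q)$. Since $m\geq1$, a Levi subgroup as in \S\ref{ss:vz} is contained in $\U(p+e,q-e)\times\U(p-e,q+e)$ for some integer $e$. Hence $R\geq2pq+2e^2$. The equality $R=2pq$ determines $\fu\cap\fp$. So exactly one archimedean representation contributes to $H^{2d}(X_\bU,M)$, and it contributes a line. It is $\varpi_\infty$, because $\Xi\neq0$. It remains to show that $m(\varpi)=1$.

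Suppose that $\varpi'\simeq\varpi$ is an automorphic representation orthogonal to $\varpi$. By (T1), its theta lift to $\U(W)$ is contained in the line spanned by the character corresponding to $\varpi$. By orthogonality and adjunction, this lift is zero. The lift of $\varpi$ is non-zero, again by adjunction.

Since $W$ is anisotropic, the Siegel--Weil formula \cite{Ich,Yam11} expresses the doubled theta integral over $[\U(W)]$ as a value or a residue of a Siegel Eisenstein series. By the basic identity of the doubling method \cite{PSR}, the norm of the theta lift of a vector then depends only on the Schwartz function and on the matrix coefficient of the vector. These norms are therefore the same for $\varpi$ and $\varpi'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tate}]
For vectors in $\varpi_f$, $\pi$ and $\pi''$, the left side of \eqref{e:compose} gives a pairing
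\[
N(\pi)\otimes N(\pi'')\otimes N(\varpi)\to L(-2d).
\]
By Lemma~\ref{l:rank} and Zariski density, we can choose these vectors to be $L$-rational and the pairing to be perfect. It is built from Hecke operators, restriction along a morphism of Shimura varieties, and cup product. It therefore respects Hodge structures and the Galois action over some number field. The same is true of the Poincar\'e pairing on $X_{V'}$,
\[
N(\pi')\otimes N(\pi'')\otimes N(\alpha^{-1})\to L(-d).
\]
We obtain an isomorphism, compatible with both structures,
\[
N(\pi')\simeq N(\pi)\otimes\mathcal C,\qquad\mathcal C=N(\varpi)(d)\otimes N(\alpha^{-1})^\vee,
\]
where $\mathcal C$ has rank one.

By Theorem~\ref{t:hodge}, the Hodge structures $N(\pi)$ and $N(\pi')$ are both isomorphic to $N(\sigma)$. Taking determinants, we see that $\mathcal C$ has type $(0,0)$ at every embedding of $L$. So $\mathcal C$ is a trivial Hodge structure.

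By \cite[Theorems~1.1 and~1.2]{DLLZ}, the $\ell$-adic cohomology of a Shimura variety with coefficients in an automorphic local system is de Rham. Its filtered module is the algebraic de Rham cohomology with its Hodge filtration, compatibly with Hecke operators. The Galois character $\mathcal C\otimes\Q_\ell$ therefore has all its Hodge--Tate weights equal to zero. By Sen's theorem it is finitely ramified above $\ell$, so it has finite order by class field theory. Any generator of $\mathcal C$ now gives the required isomorphism.
\end{proof}

\part{Existence of links}

\section{Periods along $\U(1)$}

In this section $n\in\{2,3,4\}$. We take $s\in\cS$ to be trivial at the real places, so that $\U(V^s)$ is quasi-split there.

\subsection{From periods to links}
Let $\mathbb H$ be a hyperbolic plane, $W_1$ a line, and $a\in F^\times$. We consider the following periods of $\pi^s$ against a character of $\U(W_1)$, defined in \cite{GGP}:
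\begin{itemize}
\item for $n=2$, the period along $\U(W_1)$, where $V^s=\langle a\rangle\oplus W_1$;
\item for $n=3$, the Fourier--Jacobi period attached to $\psi_a$, where $V^s=\mathbb H\oplus W_1$;
\item for $n=4$, the Bessel period, where $V^s=\mathbb H\oplus\langle a\rangle\oplus W_1$.
\end{itemize}
The associated $L$-function is $L(\cdot,\Pi\otimes\chi)$ for a character $\chi$ restricting to $\eta_{E/F}^n$. We speak of an \emph{$(a,\chi)$-period}. The Gan--Gross--Prasad conjectures, which are theorems in these cases, give the following.

\begin{itemize}
\item[(G1)] There is a fixed $c''\in\A^\times$ such that $\pi^s_v$ has a non-zero local $(a,\chi)$-functional if and only if $s_v=(\epsilon_\chi\kappa_a\kappa_{c''})_v$ \cite{BP,GI,Xue1,Xue2}.
\item[(G2)] If $\pi^s$ has a non-zero $(a,\chi)$-period, then $L(\frac12,\Pi\otimes\chi)\neq0$. See \cite[Theorem~1.1]{BLX} for $n=3$, and \cite{BPC} for $n=2,4$.
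\end{itemize}

\begin{lemma}\label{l:link}
There are $a_0\in F^\times$ and $c\in\A^\times$, independent of $s$, with the following property. Assume that $\pi^s$ has a non-zero $(a,\chi)$-period. Then $(\psi_{a_0a},\chi)$ is a link from any member $\pi$ to the member obtained by multiplying the label of $\pi$ by $s\kappa_c$ at the finite places.
\end{lemma}

\begin{proof}
By (G1), we have $\epsilon_\chi=s\kappa_a\kappa_{c''}$ at all places. At a real place $v$ this function is constant. The exponents of $\Pi\otimes\chi$ at $v$ thus have a common sign. This sign is that of $a_v$ multiplied by a constant depending only on $v$.

Choose $a_0$ with the appropriate signs. The exponents are then negative for $\Phi(\psi_{a_0a})$. By (G2), the central value is non-zero. By (T3) and (T4), the lift of $\pi$ is a member. By (T2), the label is multiplied by $\epsilon_\chi\kappa_{a_0a}\kappa_{c'}=s\kappa_c$, where $c=a_0c'c''$.
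\end{proof}

\subsection{Ranks two and three}

\begin{prop}\label{p:23}
Let $n\leq3$. Then $\pi^s$ has a non-zero $(a,\chi)$-period in which $a$ has prescribed signs and all exponents of $\Pi\otimes\chi$ have absolute value at least $\frac32$.
\end{prop}

\begin{proof}
Choose $a$ with the prescribed signs. By (G1), we can choose $\chi_\infty$, with exponents as required, such that the archimedean functionals are non-zero. By real approximation, a non-zero automorphic form does not vanish identically on the finite adelic points. Hence any non-zero vector of $\pi^s_\infty$ is the archimedean component of a form $\varphi$ with $\varphi(1)\neq0$.

Let $n=2$. The space $V^s$ represents $a$ by the Hasse--Minkowski theorem. Take $\varphi_\infty$ to be an eigenvector of $\U(W_1)(F_\infty)$ for the chosen character, and expand $\varphi$ on the compact abelian group $[\U(W_1)]$.

Let $n=3$. The space $V^s$ is isotropic. Let $J$ be the Jacobi group, that is, the semi-direct product of the Heisenberg group and $\U(W_1)$. For $t\in F_\infty$ near $a$, let $\nu_t$ be the Heisenberg--Weil representation of $J(F_\infty)$ attached to $\psi_t$, twisted by the chosen character. We realize the $\nu_t$ on a fixed Schwartz space.

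By tempered intertwining \cite[Theorem~1.2]{BLX}, there are vectors $\varphi_0$ and $e$ such that
\[
\int_{J(F_\infty)}\langle\pi^s_\infty(g)\varphi_0,\varphi_0\rangle\,\overline{\langle\nu_t(g)e,e\rangle}\,dg\neq0
\]
for $t=a$. The integral converges absolutely and is continuous in $t$, because $\pi^s_\infty$ is a discrete series. Let $b\geq0$ be a smooth bump function supported close to $a$, and put
\[
\mathbf f(g)=\int b(t)\,\overline{\langle\nu_t(g)e,e\rangle}\,dt.
\]
This is a Schwartz function on $J(F_\infty)$, and $\varphi_\infty=\pi^s_\infty(\mathbf f)\varphi_0$ is non-zero. By the orthogonality relations, $\mathbf f$ kills every irreducible unitary representation of $J(F_\infty)$ other than the $\nu_t$ with $b(t)\neq0$.

The quotient $[J]$ is compact, and $\varphi$ restricts to a non-zero function on it. This function lies in the image of $\mathbf f$. It therefore has a non-zero component along a theta representation attached to some $\psi_{a'}$, twisted by a character with the chosen archimedean part. Here $a'\in F^\times$ is close to $a$ in $F_\infty$, so it has the same signs. This component is the required period.
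\end{proof}

\subsection{Rank four}

\begin{lemma}\label{l:local}
Let $n$ be any even integer and $v$ a finite non-split place. For every $x\in F_v^\times$, there is a character $\chi_v$ of $E_v^\times/F_v^\times$ with $\epsilon_{\chi_v}=\kappa_x$. If $\Pi_v$ is a twist of the Steinberg representation, there is also one with $\epsilon_{\chi_v}=-1$.
\end{lemma}

\begin{proof}
Take $y\in xN(E_v^\times)$ of large absolute value. The character $1+w\mapsto\psi_v^E(yw)$, defined for small $w$, is trivial on the elements of $F_v^\times$. Extend it to a character $\chi_v$ of $E_v^\times/F_v^\times$. For $\phi\in I_v$, the stability of root numbers \cite[Lemme~4.16]{Del} gives
\[
\epsilon(\tfrac12,\phi\otimes\chi_v,\psi_v^E)=\epsilon(\tfrac12,\chi_v,\psi_v^E)^{\dim\phi}\det\phi(y)^{-1}=\eta_{E/F,v}(y)^{\dim\phi}.
\]
We used that a conjugate orthogonal character has root number $1$ \cite[\S5]{GGP}, and that $\phi$ is conjugate symplectic. For the second assertion, choose $\chi_v$ such that $\Pi_v\otimes\chi_v$ is the Steinberg representation. Its root number is $(-1)^{n-1}$.
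\end{proof}

\begin{prop}\label{p:4}
Let $n=4$. Let $T$ be a non-empty set of finite non-split places at which $\Pi$ is a twist of the Steinberg representation. Assume that $s_v=-1$ for $v\in T$, and that $s_v$ is of the form $\kappa_{x_v}$ at the other finite places. Then $\pi^s$ has a non-zero $(a,\chi)$-period for some $a$ and $\chi$.
\end{prop}

\begin{proof}
The space $V^s$ is isotropic, and it is not split at the places in $T$. So $V^s=\mathbb H\oplus V_2$ with $V_2$ anisotropic. Let $V_3$ be the sum of $\mathbb H$ and a line in $V_2$, and put $G'=\U(V_3)$. We first show that $\pi^s$ has a non-zero period along $G'$ against a globally generic cuspidal representation.

\emph{Step 1: choice of local vectors.}
Let $S$ consist of the real places and of the non-split places where $E/F$ or $\Pi$ is ramified. Fix a split place $u$.

At $u$, choose a non-zero $\varphi_u\in\pi^s_u$ in a supercuspidal Bernstein block of $G'(F_u)=\GL_3(F_u)$. This is possible because $\pi^s_u$ is generic, and so pairs non-trivially with every supercuspidal representation of $\GL_3$ \cite{JPSS}.

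At a finite $v\in S$, consider tempered principal series of $G'(F_v)$ with parameter $\xi\oplus(\xi^c)^{-1}\oplus\chi_v$, where $\xi\xi^c$ is ramified. Their Bernstein blocks contain only irreducible principal series, which are generic. By the local conjecture for $\U(4)\times\U(3)$ \cite{BP}, such a representation pairs with the representation of label $\epsilon_{\chi_v}\kappa_y$, where $y$ does not depend on $\chi_v$. By Lemma~\ref{l:local}, we can make this label equal to $s_v$. We choose $\varphi_v\neq0$ in the dual block.

At a real place, $\pi^s_v$ is a generic discrete series of $\U(2,2)$. The highest weights $(x_1,x_2)$ and $(y_1,y_2)$ of the two factors of its lowest $K$-type satisfy $x_1>y_1\geq x_2>y_2$, up to exchanging the factors. This $K$-type therefore contains a $\U(2)\times\U(1)$-type $(k_1,k_2;l)$ with $k_1\geq l\geq k_2$. We take $\varphi_v$ of that type. In a generic $L$-packet of $\U(2,1)$, the non-generic members are the holomorphic and antiholomorphic discrete series and their limits. All their $K$-types satisfy $k_2>l$ or $l>k_1$, so none of them contains our type or its dual.

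\emph{Step 2: a generic constituent.}
By weak approximation, we can choose the remaining components so that $\varphi(1)\neq0$. The restriction of $\varphi$ to $[G']$ is rapidly decreasing, and it is cuspidal by the choice of $\varphi_u$. It thus pairs non-trivially with a cuspidal representation $\sigma$ of $G'$.

As $\sigma_u$ is supercuspidal, the base change of $\sigma$ is cuspidal. All local parameters of $\sigma$ are therefore generic. The representation $\sigma_v$ is generic at the split places, and at the places of $S$ by Step~1.

At any other place, $\phi_v$ is unramified and conjugate symplectic of even dimension, so it has the form $\rho\oplus(\rho^c)^\vee$. Its tensor product with any conjugate orthogonal parameter then has root number $1$. By the local conjecture for generic parameters \cite[Proposition~9.3]{GI}, the label of $\sigma_v$ is of the form $\kappa_y$. In odd dimension this means that $\sigma_v$ is generic.

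So $\sigma$ is generic at every place. Its packet contains a globally generic representation \cite{GRS}, and each local packet of $G'$ contains only one generic representation. By multiplicity one, $\sigma$ is globally generic.

\emph{Step 3: the Bessel period.}
Let $N$ be the unipotent radical of the stabilizer in $\U(V^s)$ of an isotropic line of $\mathbb H$. Its center $Z$ is also the center of a maximal unipotent subgroup of $G'$.

The cusp forms on $G'$ whose constant term along $Z$ vanishes span a closed invariant subspace. By multiplicity one, this subspace is a sum of irreducible constituents of the cuspidal spectrum, and none of them is globally generic. By Step~2, the constant term of $\varphi$ along $Z$ is therefore non-zero.

Expand this constant term along $N/Z\simeq V_2$. As $\varphi$ is cuspidal, some coefficient indexed by a vector $w\neq0$ is non-zero. The vector $w$ is anisotropic. Expanding further along $[\U(W_1)]$, where $W_1$ is the orthogonal of $w$ in $V_2$, gives a non-zero Bessel period.
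\end{proof}

\section{Proof of Theorem~\ref{t:uncond}}

For two members $\pi$ and $\pi'$, let $\delta$ be the product of their labels at the finite places. We extend $\delta$ and $\kappa_c$ by $1$ at the real places. Then $\delta\in\cS$, because $V$ and $V'$ have the same signatures.

\subsection{Ranks two and three}
Apply Proposition~\ref{p:23} and Lemma~\ref{l:link} with $s=1$. The resulting link joins two members, so $\kappa_c\in\cS$.

Now apply them with $s=\delta\kappa_c$ and $a$ totally positive. We get a strict link from $\pi$ to $\pi'$. With $s=\kappa_c$ and $a$ totally negative, we get a strict link from $\pi'$ to itself, of the conjugate type. Assertion (1) follows from Theorem~\ref{t:tate} with $\sigma=\pi'$.

\subsection{Rank four}
Let $T$ be the set of places where $V$ and $V'$ differ. Then $\delta_v=-1$ for $v\in T$, and $\delta_v=1$ elsewhere. As $n$ is even, we have $\kappa_c(z)=1$ at every place, and $\kappa_c$ is trivial on $T$. So $s=\delta\kappa_c$ lies in $\cS$ and satisfies the hypotheses of Proposition~\ref{p:4}. Lemma~\ref{l:link} gives a link from $\pi$ to $\pi'$. Assertion (2) follows from Theorem~\ref{t:hodge}.

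\subsection{Arbitrary rank}
Let $T$ be the set of places where $V$ and $V'$ differ. It has even cardinality. Choose totally positive definite spaces $V_0,V_0'$ of dimension $n$ which differ exactly at $T$. We also require that $V_{0,v}\simeq V_v$ at every finite place where $\U(V_v)$ is not quasi-split.

Fix $(\psi,\chi)$ such that condition (2) of Definition~\ref{d:link} holds in weight $\lambda$, and fix a split place $u$. By (T3), the Weil representation of the compact pair $(\U(V_0),\U(V'_0))$ contains a non-zero vector $f_\infty$ of type $V_\lambda\boxtimes V_\lambda^\vee$. At $u$, the Weil representation contains $C_c^\infty(\GL_n(F_u))$ up to a twist. So it has a non-zero vector $f_u$ in any given supercuspidal block.

Work in a Schr\"odinger model. By weak approximation, $f_\infty\otimes f_u$ is non-zero at some rational point. At the other places, take the characteristic function of a small neighborhood of this point. By rapid decay, the theta series is then non-zero at the identity.

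Hence some automorphic representation $\pi_0$ of $\U(V_0)$, of weight $\lambda$ and supercuspidal at $u$, has a non-zero theta lift to $\U(V_0')$. Its base change $\Pi$ is cuspidal. By (T4), we have $L(\frac12,\Pi\otimes\chi)\neq0$. By (T2), the correspondence $\theta_{\psi,\chi}$ changes the discriminant exactly at $T$, on all the local packets of $\Pi$.

By the choice of $V_0$, the representation $\Pi$ has a member $\pi$ on $V$. Then $(\psi,\chi)$ is a link from $\pi$ to a member on $V'$, and Theorem~\ref{t:hodge} applies. Varying the block at $u$ gives infinitely many $\Pi$. This proves assertion (3). \qed

\end{document}
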